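\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{claim}[prop]{Claim}
\newtheorem{defi}[prop]{Definition}
\newtheorem{problem}[prop]{Problem}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Steady solitons as limits of ancient flows]{Steady Ricci solitons as limits of ancient flows with nonnegative sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $\kappa$-noncollapsed Type II ancient Ricci flows with bounded nonnegative sectional curvature whose scalar curvature is nondecreasing in time up to a constant factor. We prove that every such flow has a rescaled limit covered by the product of a Euclidean space and a steady gradient Ricci soliton with linear curvature decay. No differential Harnack inequality is used. It follows that, in every dimension, a nonflat $\kappa$-noncollapsed steady soliton with nonnegative sectional curvature either has linear curvature decay or reduces to a lower dimensional steady soliton which does.
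\end{abstract}

\maketitle

\section{Introduction}

Steady Ricci solitons are the expected models for Type II behavior of the Ricci flow. The basic evidence is a theorem of Hamilton \cite{H3}: a simply connected eternal solution with positive curvature operator whose scalar curvature attains its space-time maximum is a steady gradient soliton. Cao proved the K\"ahler version \cite{Ca}, and Brendle extended the theorem to nonnegative complex sectional curvature \cite{Br1}. In all three cases the soliton field comes from the equality case of a matrix Harnack inequality.

Much of the theory of steady solitons, however, assumes only that the \emph{sectional} curvature is nonnegative. This is so in Brendle's uniqueness theorem \cite{Br3} and in the nonexistence theorem of Deng and Zhu for noncollapsed K\"ahler solitons \cite{DZ1}. Under this hypothesis no matrix Harnack inequality is available, and one is led to the following question.

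\begin{problem}\label{prob-1}
Does every Type II ancient solution with nonnegative sectional curvature have a nontrivial steady soliton as a limit?
\end{problem}

A related question concerns the solitons themselves. Deng and Zhu showed that a $\kappa$-noncollapsed steady soliton with nonnegative curvature operator, positive Ricci curvature and an equilibrium point splits off a line at infinity \cite[Theorem 1.6]{DZ1}. Chow, Deng and Ma \cite{CDM} and Chan, Ma and Zhang \cite{CMZ} studied this dimension reduction under nonnegative sectional curvature. In dimension four, a classification was recently obtained by Deng \cite{De}; see also Fang \cite{Fa}. In general the reduced flow is only an ancient solution. Even when it is eternal, it carries no evident soliton field if the curvature of the original soliton decays, because the potential does not survive the rescaling.

\begin{problem}\label{prob-2}
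Does a $\kappa$-noncollapsed steady soliton with nonnegative sectional curvature, whose curvature decays more slowly than linearly, reduce to a steady soliton of lower dimension?
\end{problem}

In this paper we answer Problem \ref{prob-2} in all dimensions, and Problem \ref{prob-1} for noncollapsed solutions whose scalar curvature is almost monotone. A \emph{model} of a Ricci flow is the universal cover of a rescaled limit which is eternal, nonflat and of bounded curvature (cf.\ Definition \ref{def-model}). A noncompact manifold has \emph{linear curvature decay} if $C^{-1}\le\rho R\le C$ outside a compact set, where $\rho$ is the distance from a fixed point.

\begin{theo}\label{theorem-ancient}
Let $(M^n,g(t))$, $t\le0$, be a complete $\kappa$-noncollapsed ancient solution with bounded nonnegative sectional curvature. Assume that it is of Type II, that is, $\sup|t|R=\infty$, and that for some $\Lambda\ge1$,
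\begin{equation}\label{monotone}
R(x,s)\le\Lambda R(x,t),\qquad\forall~x\in M,~s\le t.
\end{equation}
Then it has a model $\R^j\times S$, where $S$ is a steady gradient Ricci soliton on $\R^{n-j}$, $n-j\ge3$, with positive Ricci curvature and linear curvature decay.
\end{theo}

Condition (\ref{monotone}) holds with $\Lambda=1$ whenever the trace Harnack inequality holds, and on every steady gradient soliton with nonnegative Ricci curvature. For solitons we therefore need no extra assumption.

\begin{theo}\label{theorem-soliton}
Let $(M^n,g,f)$ be a complete nonflat $\kappa$-noncollapsed steady gradient Ricci soliton with nonnegative sectional curvature. Then either $M$ is diffeomorphic to $\R^n$ and has positive Ricci curvature and linear curvature decay, or it has a model $\R^j\times S$ with $j\ge1$ and $S$ as in Theorem \ref{theorem-ancient}.
\end{theo}

Thus solitons with linear curvature decay, the class studied in \cite{DZ2}, occur as limits of all the others. Both theorems follow from a substitute for Hamilton's theorem, in which (\ref{monotone}) is not assumed and the curvature need not attain its maximum.

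\begin{theo}\label{theorem-eternal}
Let $(M^n,g(t))$, $t\in\R$, be a complete $\kappa$-noncollapsed eternal solution with bounded nonnegative sectional curvature. Assume that $\inf_tR(o,t)>0$ for some $o\in M$, and that no model of $(M,g(t))$ splits off a line. Then $n\ge3$, $M$ is diffeomorphic to $\R^n$, and $g(t)$ is a steady gradient Ricci soliton with positive Ricci curvature and linear curvature decay.
\end{theo}

We do not solve Problem \ref{prob-1} completely. We have not been able to remove (\ref{monotone}) from Theorem \ref{theorem-ancient}, where it serves only to produce a point $o$ as in Theorem \ref{theorem-eternal}. Noncollapsing is used throughout, and we do not classify the solitons $S$.

The proof of Theorem \ref{theorem-eternal} constructs the potential directly. We first show that $R\le C/\rho$ and that the end of $M$ is a neck of width $\sqrt\rho$. This yields a convex solution $w$ of the heat equation with $\nabla^2w\le C\,\Ric$. Both $\nabla^2w$ and $\Ric$ solve the Lichnerowicz heat equation. A Liouville theorem on the limit cylinders shows that $\nabla^2w-a\,\Ric$ decays faster than any power of $\rho$, for a suitable constant $a$. Finally, the $L^1$ norm of such a solution is nonincreasing, and this forces it to vanish. The cross-sections of the neck need not be round or Einstein, and we never identify them.

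Several ingredients have earlier sources. Ni evolved Busemann functions by the heat equation along Ricci flows with nonnegative sectional curvature \cite{Ni}. Brendle used the Ricci tensor as a barrier for the Lichnerowicz equation \cite{Br2}, and proved in another way that noncompact three-dimensional $\kappa$-solutions with positive curvature are solitons \cite{Br4}. The contraction in Section 5 is the classical Birkhoff--Hopf argument. The conservation of mass for $\partial_t-\Delta-R$ was exploited in \cite{BCW}.

Section 2 contains the comparison and maximum principles that we need. Section 3 proves the curvature decay. In Section 4 we construct $w$ and describe the limit cylinders. Section 5 proves the Liouville theorem, and the three main theorems are proved in Section 6.

\section{Preliminary on ancient solutions}

All solutions of $\partial_tg=-2\Ric$ below are complete and connected, with nonnegative sectional curvature. In particular,
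\begin{equation}\label{algebra}
|\Rm|\le C(n)R,\qquad 0\le2\Ric\le Rg.
\end{equation}
As in \cite{DZ1}, a metric is $\kappa$-noncollapsed if ${\rm vol}\,B(x,r)\ge\kappa r^n$ whenever $|\Rm|\le r^{-2}$ on $B(x,r)$. A flow is $\kappa$-noncollapsed if each time slice is. This property passes to smooth limits and to covers. After decreasing $\kappa$, it also passes from $\R^j\times X$ to $X$. Limits are taken by Hamilton's compactness theorem, after passing to subsequences.

\begin{defi}\label{def-model}
A limit of $(M,g(t))$ is a pointed smooth limit of flows $(M,Q_ig(t_i+Q_i^{-1}t),x_i)$ with $Q_i>0$. A model is the universal cover of a limit which is defined for all $t\in\R$, is nonflat, and has uniformly bounded curvature.
\end{defi}

For a $\kappa$-noncollapsed flow, a model of a model is a model. Indeed, let $Y$ be the universal cover of a limit $Y_0$, and let $Z$ be a limit of $Y$. Projecting the base points gives a limit $Z_0$ of $Y_0$, and the covering maps converge to a covering $Z\to Z_0$. By a diagonal argument, $Z_0$ is a limit of the original flow.

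A complete flow with bounded curvature is determined by its initial metric \cite{CZ}. If it is simply connected and is a Riemannian product at one time, then it is a product flow at all times \cite{Ko}. So a model splits off a line as soon as one time slice contains a line.

We recall Perelman's distance estimate \cite[Lemma 8.3(b)]{Pe}. If $R\le r^{-2}$ on $B_t(x,r)\cup B_t(y,r)$, then
\begin{equation}\label{distortion}
0\le-\frac{d}{dt}d_t(x,y)\le\frac{C(n)}r.
\end{equation}
The next lemma lists standard consequences of Toponogov's theorem.

\begin{lem}\label{lem-toponogov}
Let $(M,g)$ be complete and noncompact with nonnegative sectional curvature. Fix $o\in M$ and set $\sigma(r)=r^{-1}\diam\,\partial B(o,r)$.
\begin{enumerate}
\item[(i)] $\sigma$ is nonincreasing. If $\alpha=\lim_{r\to\infty}\sigma(r)$, there are rays $\gamma_1,\gamma_2$ from $o$ with $d(\gamma_1(s),\gamma_2(s))\ge\alpha s$ for all $s$.
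\item[(ii)] If $0<a=d(o,x)\le b=d(o,y)$, then $d(x,y)^2\le(a-b)^2+ab\,\sigma(a)^2$.
\item[(iii)] If $\rho_i=d(o,x_i)\to\infty$, then along a subsequence there is a ray $\gamma$ from $o$ with $d(x_i,\gamma(\rho_i))=o(\rho_i)$.
\item[(iv)] Let $(M_i,x_i)$ be a convergent sequence of such manifolds. If there are $p_i,q_i\in M_i$ whose distances from $x_i$ tend to infinity and whose comparison angle at $x_i$ tends to $\pi$, then the limit contains a line.
\end{enumerate}
\end{lem}

\begin{proof}
The comparison angle at the common initial point of two minimizing geodesics is nonincreasing in the length of each. This gives (iv) and the monotonicity in (i). The rays in (i) are limits of segments from $o$ to pairs realizing $\sigma(r)$. For (ii), replace $y$ by the point at distance $a$ on a segment from $o$ to $y$, and use the law of cosines. For (iii), take a limit of the segments from $o$ to $x_i$ and use the hinge comparison.
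\end{proof}

The Lichnerowicz heat equation for a symmetric $2$-tensor is
\begin{equation}\label{lich}
\partial_tk=\Delta_Lk.
\end{equation}
In an evolving orthonormal frame it reads $D_tk=\Delta k+2\Rm(k)$. If $e_j$ is an eigenbasis of $k$ with eigenvalues $\lambda_j$, then
$$\Rm(k)(v,v)=\sum_j\lambda_j\Rm(v,e_j,v,e_j).$$
Hence $k\ge0$ implies $\Rm(k)\ge0$. The tensors
$$\Ric,\qquad g+2(t-t_0)\Ric,\qquad \nabla^2w\quad(\text{where }\partial_tw=\Delta w)$$
all solve (\ref{lich}). We use the maximum principle in the following form (cf.\ \cite[Sections 4 and 8]{H1}, \cite[Chapter 12]{CC}).

\begin{lem}\label{lem-mp}
Suppose that $(\partial_t-\Delta_L)k\ge0$ on $M\times(a,b]$ and that the curvature is bounded.
\begin{enumerate}
\item[(i)] If $k$ is continuous up to $t=a$, has at most linear growth and satisfies $k(a)\ge0$, then $k\ge0$.
\item[(ii)] Suppose that $k\ge0$ and that the universal cover of each time slice is irreducible. If $k$ has a null vector at some point at time $b$, then $k\equiv0$ on $M\times(a,b]$.
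\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is the tensor maximum principle. For (ii), note that $D_tk-\Delta k\ge0$. By Hamilton's strong maximum principle, the rank of $k$ at any point is at least its rank at every point at earlier times. Moreover, each $a'\in(a,b)$ is the left endpoint of an open interval on which the rank is constant and the kernel is parallel. This kernel is nontrivial, so by irreducibility $k=0$ on that interval. Thus $k(a')=0$.
\end{proof}

We also use Shi's estimates, and the interior derivative estimates for the heat equation and for (\ref{lich}), on parabolic balls of radius $r$ where $|\Rm|\le r^{-2}$.

\section{Curvature decay of eternal solutions}

Until the end of the proof of Theorem \ref{theorem-eternal}, $(M,g(t),o)$ satisfies its hypotheses, normalized so that $R\le1$. We write $\rho(x,t)=d_t(o,x)$. The letters $c,C$ denote positive constants which depend on the flow but not on the point or the time. Since a compact solution with $R>0$ exists only for a finite time, $M$ is noncompact.

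Let $\mathcal K$ be the set of pointed limits of $(M,g(t_i+t),o)$, for arbitrary sequences $t_i$. It is sequentially compact and contains the time translates of $(M,g(t),o)$. Every member of $\mathcal K$ again satisfies the hypotheses of Theorem \ref{theorem-eternal}.

\begin{lem}\label{lem-irreducible}
Every $Y\in\mathcal K$ has an irreducible universal cover and positive Ricci curvature. Moreover, $\Ric\ge cg$ on $B_t(o,1)$ for all $t$.
\end{lem}

\begin{proof}
The universal cover of $Y$ is a model, so it has no flat factor. Suppose that it is a product $Y_1\times Y_2$. Both factors are nonflat and eternal, hence noncompact. Fix a base point in $Y_1$ and move the base point of $Y_2$ along a ray. The limit is a model which contains a line, a contradiction. Positivity of $\Ric$ now follows from Lemma \ref{lem-mp}(ii), and the uniform bound follows from the compactness of $\mathcal K$.
\end{proof}

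By (\ref{distortion}), there is $C_0\ge1$ such that
\begin{equation}\label{lipschitz}
0\le d_s(x,y)-d_t(x,y)\le C_0(t-s),\qquad s\le t.
\end{equation}
By Lemma \ref{lem-irreducible}, a minimizing geodesic from $o$ of length at least $1$ loses length at a definite rate. Hence there is $c_0\in(0,1)$ such that, if $\rho(x,t)\ge1$,
\begin{equation}\label{speed}
\rho(x,t)+c_0(t-s)\le\rho(x,s)\le\rho(x,t)+C_0(t-s),\qquad s\le t.
\end{equation}
The same inequalities hold on every member of $\mathcal K$. We next show that all asymptotic cones are rays, uniformly in time.

\begin{lem}\label{lem-thin}
$\sup_t\,r^{-1}\diam_t\,\partial B_t(o,r)\to0$ as $r\to\infty$.
\end{lem}

\begin{proof}
If the lemma fails, then by Lemma \ref{lem-toponogov}(i) and compactness there is $Y\in\mathcal K$ with
$$\alpha=\lim_{r\to\infty}r^{-1}\diam_0\,\partial B_0(o,r)>0.$$
We work on $Y$. By (\ref{lipschitz}), the corresponding limit equals $\alpha$ at every time.

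\begin{claim}\label{claim-small}
For each $\delta>0$ there is $A_0$ such that $R(x,t)\le\delta$ whenever $\rho(x,0)\ge A_0(1+|t|)$.
\end{claim}

Otherwise there are $(x_i,t_i)$ with $R(x_i,t_i)>\delta$ and $\rho_i=\rho(x_i,0)\ge i(1+|t_i|)$. Choose a ray $\gamma$ at time $0$ by Lemma \ref{lem-toponogov}(iii). The comparison angle at $x_i$ between $o$ and $\gamma(2\rho_i)$ tends to $\pi$. This remains true at time $t_i$, since distances change by $o(\rho_i)$. The limit at $(x_i,t_i)$, without rescaling, then gives a model containing a line. This contradiction proves the claim.

Fix $\delta>0$ and $A\ge A_0+C_0+1$, and let $\tau$ be large. At time $-\tau$ choose rays as in Lemma \ref{lem-toponogov}(i), and put $x=\gamma_1(A\tau)$, $y=\gamma_2(A\tau)$. By (\ref{speed}),
$$(A-C_0)\tau\le\rho(x,0),\ \rho(y,0)\le(A-c_0)\tau.$$
For $t\in[-\tau,0]$ we have $B_t(x,\delta^{-1/2})\subset B_0(x,\delta^{-1/2})$, and likewise for $y$. So Claim \ref{claim-small} gives $R\le\delta$ on these balls. By (\ref{distortion}),
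$$d_0(x,y)\ge(\alpha A-C(n)\sqrt\delta)\tau.$$
Choose $\delta$ with $C(n)\sqrt\delta\le\alpha c_0/2$. Apply Lemma \ref{lem-toponogov}(ii) at time $0$, divide by $\tau^2$, and let $\tau\to\infty$. We obtain
$$\alpha^2(A-c_0/2)^2\le C_0^2+\alpha^2(A-c_0)^2.$$
This is false for large $A$.
\end{proof}

\begin{prop}\label{prop-decay}
$R(x,t)\le C(1+\rho(x,t))^{-1}$ on $M\times\R$.
\end{prop}

\begin{proof}
Suppose that $R\rho$ is unbounded. Set $\eta=(4+4C_0)^{-1}$ and
$$U(y,s)=\{(x,t):d_s(x,y)+|t-s|\le\eta\rho(y,s)\}.$$
On $U(y,s)$ we have $\rho\ge\frac34\rho(y,s)$. If $R>2R(y,s)$ at a point of $U(y,s)$, move to that point. This increases $R\rho$, and the process stops because $R\le1$. We thus find $(y_i,s_i)$ such that $Q_i=R(y_i,s_i)$ and $\rho_i=\rho(y_i,s_i)$ satisfy
$$Q_i\rho_i\to\infty,\qquad R\le2Q_i~\text{ on }U(y_i,s_i).$$
Since $Q_i\le1$, we also have $\sqrt{Q_i}\rho_i\to\infty$. Rescaling by $Q_i$ gives a nonflat eternal limit with bounded curvature.

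Let $\gamma_i$ be a ray from $o$ at time $s_i$. By Lemma \ref{lem-thin}, $d_{s_i}(y_i,\gamma_i(\rho_i))=o(\rho_i)$. So the comparison angle at $y_i$ between $o$ and $\gamma_i(2\rho_i)$ tends to $\pi$, and the limit contains a line. This contradicts our hypothesis on models.
\end{proof}

Proposition \ref{prop-decay} and (\ref{distortion}) give
\begin{equation}\label{far-distortion}
-\frac d{dt}d_t(x,y)\le\frac C{\sqrt m}\qquad\text{if }\rho(x,t),\rho(y,t)\ge m\ge1.
\end{equation}
We use this to bound the width of the end.

\begin{lem}\label{lem-width}
Let $\gamma$ be a ray from $o$ at time $t$, and let $b(x)=\lim_{s\to\infty}(s-d_t(x,\gamma(s)))$. Then, with $\rho=\rho(x,t)$,
\begin{equation}\label{width}
d_t(x,\gamma(\rho))\le C\sqrt{1+\rho},\qquad\rho-C\le b(x)\le\rho.
\end{equation}
\end{lem}

\begin{proof}
We may assume that $\rho$ is large. For $y$ with $\rho(y,t)>1$, let $T(y)>t$ be the first time at which $\rho(y,\cdot)=1$. By (\ref{speed}), $T$ is continuous and $T(y)-t$ is comparable to $\rho(y,t)-1$. So there is a point $y$ on $\gamma$ with $T(y)=T(x)=:T$. At a time $t'\in[t,T]$, both $x$ and $y$ have distance at least $1+c_0(T-t')$ from $o$. By (\ref{far-distortion}),
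$$d_t(x,y)\le d_T(x,y)+C\int_t^T\frac{dt'}{\sqrt{1+c_0(T-t')}}\le2+C\sqrt\rho.$$
The first inequality in (\ref{width}) follows by the triangle inequality.

Let $\gamma(s_0)$ be a point of $\gamma$ nearest to $x$, at distance $D\le C\sqrt\rho$. Then $s_0>0$, and a segment from $x$ meets $\gamma$ orthogonally at $\gamma(s_0)$. The hinge comparison gives
$$\rho^2\le s_0^2+D^2,\qquad d_t(x,\gamma(s))^2\le(s-s_0)^2+D^2.$$
Hence $b(x)\ge s_0\ge\rho-D^2/\rho\ge\rho-C$. The upper bound for $b$ is clear.
\end{proof}

\section{Asymptotic geometry of eternal solutions}

The Busemann function is convex, while the distance function has an upper Hessian bound. By Lemma \ref{lem-width} they differ by a bounded amount. The heat equation forgets this difference, so a single function inherits both bounds.

\begin{prop}\label{prop-w}
There is a solution $w$ of $\partial_tw=\Delta w$ on $M\times\R$ with
\begin{equation}\label{w-bound}
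0<\nabla^2w\le C\,\Ric.
\end{equation}
In particular, $M$ is diffeomorphic to $\R^n$.
\end{prop}

\begin{proof}
Let $T$ be large and $L=c_0T/2$. Choose a smooth convex function $\chi$ with $\chi'=0$ on $(-\infty,L/2]$, $\chi'=1$ on $[L,\infty)$ and $\chi''\le C/L$. At time $-T$, let $b$ be as in Lemma \ref{lem-width}. Then $\chi(b)$ is convex, and $\nabla^2\chi(\rho)\le CT^{-1}g$ in the support sense. Both functions are $1$-Lipschitz, and their difference is bounded by $C$.

Since the time slice has bounded geometry, we may smooth them by Riemannian convolution at a small fixed radius \cite{GW}. This gives $2$-Lipschitz functions $\phi^-$ and $\phi^+$, within $1$ of $\chi(b)$ and $\chi(\rho)$ respectively. They have bounded Hessians and satisfy
$$\nabla^2\phi^-\ge-T^{-2}g,\qquad\nabla^2\phi^+\le CT^{-1}g.$$
Let $w^\pm$ solve the heat equation with initial values $\phi^\pm$ at time $-T$. Along the Ricci flow, $(\partial_t-\Delta)|\nabla w^\pm|^2=-2|\nabla^2w^\pm|^2$, so $|\nabla w^\pm|\le2$. Lemma \ref{lem-mp}(i) gives
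\begin{equation}\label{hessian-pm}
\begin{aligned}
\nabla^2w^-&\ge-T^{-2}\big(g+2(t+T)\Ric\big),\\
\nabla^2w^+&\le CT^{-1}\big(g+2(t+T)\Ric\big).
\end{aligned}
\end{equation}
The difference $v=w^+-w^-$ is bounded by $C$. The function $v^2+2(t+T)|\nabla v|^2$ is a subsolution of the heat equation, so
\begin{equation}\label{grad-v}
|\nabla v|^2\le C(t+T)^{-1}.
\end{equation}
By interior estimates, $w^+-w^+(o,0)$ converges smoothly, along a sequence $T\to\infty$, to a solution $w$ on $M\times\R$. By (\ref{grad-v}), $dw^-$ also converges to $dw$. Thus (\ref{hessian-pm}) yields $0\le\nabla^2w\le C\,\Ric$.

We now show that $w$ is not constant. Fix $x$ with $\rho_0=\rho(x,0)$ large, and let $T\ge\rho_0$. For $t\in[-T/2,0]$, the number $\rho=\rho(x,t)$ is comparable to $\rho_0+|t|$, and in particular $\rho\le CT$. On a backward parabolic ball of radius $c\sqrt\rho$ about $(x,t)$ we have $|\Rm|\le C/\rho$. There (\ref{grad-v}) and interior estimates give $|\nabla^2v|\le C(T\rho)^{-1/2}\le C/\rho$. Together with (\ref{hessian-pm}), this gives
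$$|\nabla^2w^+|\le C\rho^{-1}$$
on that ball, and hence $|\nabla^3w^+|\le C\rho^{-3/2}$ at $(x,t)$. Therefore
$$\partial_t|\nabla w^+|^2=2\langle\nabla w^+,\nabla\Delta w^+\rangle+2\Ric(\nabla w^+,\nabla w^+)\ge-C\rho^{-3/2}$$
at $x$. Integrating in time, we get
\begin{equation}\label{gradient-persist}
|\nabla w^+|^2(x,0)\ge|\nabla w^+|^2(x,-T/2)-C\rho_0^{-1/2}.
\end{equation}

Put $\ell=T^{1/4}$. At time $-T$, follow an asymptotic ray from $x$ to a point $x'$ with $d_{-T}(x,x')=\ell$ and $b(x')=b(x)+\ell$. By (\ref{speed}) and (\ref{width}), $b(x)\ge L$ for large $T$. So $\phi^-(x')-\phi^-(x)\ge\ell-2$. During $[-T,-T/2]$, both points satisfy $\rho\ge cT$, and (\ref{hessian-pm}) gives
$$\partial_tw^+\le C/T,\qquad\partial_tw^-\ge-C/T$$
at both points. Since $|v|\le C$, the value of $w^+$ at each point changes by at most $C$ during this interval. Thus, at time $-T/2$,
$$w^+(x')-w^+(x)\ge\ell-C,\qquad d_{-T/2}(x,x')\le\ell.$$
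Since $|\nabla^2w^+|\le C/T$ on $B_{-T/2}(x,\ell)$, we obtain $|\nabla w^+|(x,-T/2)\ge1-o(1)$ as $T\to\infty$. By (\ref{gradient-persist}), $\nabla w(x,0)\ne0$ once $\rho_0$ is large enough.

If $\nabla^2w$ had a null vector, it would vanish at all earlier times by Lemma \ref{lem-mp}(ii), and then at all times by Lemma \ref{lem-mp}(i). So $\nabla w(\cdot,0)$ would be a nonzero parallel field, contrary to $\Ric>0$. This proves (\ref{w-bound}).

A closed totally geodesic submanifold of positive dimension carries no strictly convex function. Hence the soul of $M$ is a point, and $M$ is diffeomorphic to $\R^n$ \cite{CG}.
\end{proof}

Next we describe the limits along the end.

\begin{prop}\label{prop-neck}
Let $\rho_i=\rho(x_i,t_i)\to\infty$ and $g_i(t)=\rho_i^{-1}g(t_i+\rho_it)$ for $t\le0$. Then a subsequence of $(M,g_i(t),x_i)$ converges to $(\R\times N,dz^2+g_N(t))$, where $N$ is a closed simply connected homology sphere of dimension $n-1\ge2$, and
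\begin{equation}\label{type-I}
0<R_N\le\frac C{1+|t|},\qquad\diam(N,g_N(t))\le C\sqrt{1+|t|}.
\end{equation}
Consequently, $R\ge c/\rho$ wherever $\rho$ is sufficiently large.
\end{prop}

\begin{proof}
On any fixed rescaled ball about $x_i$, (\ref{speed}) shows that $\rho$ is comparable to $\rho_i(1+|t|)$ at rescaled time $t$, for large $i$. So Proposition \ref{prop-decay} gives a complete ancient limit with $R\le C/(1+|t|)$.

At each time $t$, the rays in Lemma \ref{lem-width} converge to a line, and every point of the limit lies within $C\sqrt{1+|t|}$ of it. Hence each time slice is the product of a line and a compact manifold with the stated diameter bound. By forward uniqueness from arbitrarily early times, the limit is a product flow $\R\times N$. If $N$ were flat, then $\R\times N$ would be a flat manifold with linear volume growth, which is not $\kappa$-noncollapsed. Thus $n\ge3$ and $R_N>0$. The lower bound for $R$ follows, since the sequence $(x_i,t_i)$ was arbitrary.

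It remains to find the topology of $N$. Work at time $t_i$, and let $\Sigma_i=\{\rho=\rho_i\}$. By (\ref{width}), $\Sigma_i$ lies in a fixed rescaled ball about $x_i$. On that ball, the minimizing geodesics to $o$ converge to rays tangent to one of the two fields $\pm\partial_z$. So $\rho$ is strictly monotone along the $z$-curves, and $\Sigma_i$ is a graph over $N$.

By Lemma \ref{lem-thin}, if $\rho(x)$ is large, the comparison angle at $x$ between $o$ and $\gamma(2\rho(x))$ is obtuse, where $\gamma$ is a ray from $o$. Hence $\rho$ has no critical points on $\{\rho\ge\rho_i\}$, and this set is homeomorphic to $\Sigma_i\times[0,\infty)$ \cite{GS}. Since $M$ is diffeomorphic to $\R^n$, the compact manifold $\{\rho\le\rho_i\}$ is contractible, so its boundary is a homology sphere. Since $\R^n$ is simply connected at infinity for $n\ge3$, this boundary is simply connected.
\end{proof}

A simply connected homology sphere is not a nontrivial product. By de Rham's theorem, every metric on $N$ is therefore irreducible. This is the only use we make of the topology of $N$.

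\section{A Liouville theorem on cylinders}

We write $s=s(t)=1+|t|$ for $t\le0$.

\begin{prop}\label{prop-liouville}
Let $\R\times N$ be a limit in Proposition \ref{prop-neck}. Let $u$ solve (\ref{lich}) on $\R\times N\times(-\infty,0]$ with
\begin{equation}\label{growth}
|u|\le\frac Cs\Big(1+\log s+\frac{|z|}{\sqrt s}\Big).
\end{equation}
Then $u=a\,\Ric$ for a constant $a$.
\end{prop}

\begin{proof}
The tensor $\partial_zu$ also solves (\ref{lich}). By interior estimates it satisfies (\ref{growth}) with an extra factor $s^{-1/2}$. Fix $t_0<0$ and put $s_0=s(t_0)$. Let $\psi(z,t)$ solve $\partial_t\psi=\partial_z^2\psi$ with
$$\psi(z,t_0)=Cs_0^{-3/2}\big(1+\log s_0+|z|s_0^{-1/2}\big).$$
The tensor $g+2(t-t_0)\Ric$ is parallel in the $z$-direction, so its product with $\psi$ solves (\ref{lich}). By Lemma \ref{lem-mp}(i),
$$\pm\partial_zu\le\psi\,\big(g+2(t-t_0)\Ric\big).$$
At a fixed point and time, the right side is $O(s_0^{-1/2}\log s_0)$ as $t_0\to-\infty$. Thus $\partial_zu=0$, and $|u|\le Cs^{-1}(1+\log s)$.

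Since $\Rm(u)(\partial_z,\cdot)=0$, the function $|u(\partial_z,\cdot)|^2$ is a subsolution of the heat equation on $N$. It tends to zero uniformly as $t\to-\infty$, so it vanishes. We may therefore regard $u$ as a solution on $N$.

By (\ref{type-I}) and noncollapsing, the flows $s(t_i)^{-1}g_N(t_i+s(t_i)t)$, $t\in[-1,0]$, subconverge to a flow on $N$ for every sequence $t_i\le0$. Every such limit is irreducible and nonflat, so it has $\Ric>0$ for $t>-1$ by Lemma \ref{lem-mp}(ii). In particular, $\Ric_N\ge cs^{-1}g_N$. Define
$${\rm osc}(t)=\min\{a_2-a_1:\ a_1\Ric\le u\le a_2\Ric\text{ on }N\text{ at time }t\}.$$
Then ${\rm osc}(t)\le C(1+\log s)$.

\begin{claim}\label{claim-contract}
There is $\theta<1$ such that ${\rm osc}(t)\le\theta\,{\rm osc}(t-s(t))$ for all $t\le0$.
\end{claim}

Suppose not. After subtracting multiples of $\Ric$, normalizing and rescaling, we obtain solutions $u_i$ on the time interval $[-1,0]$ whose oscillations at time $0$ tend to $1$. By Lemma \ref{lem-mp}(i), they satisfy $0\le u_i\le\Ric$ throughout. They subconverge smoothly on $(-1,0]$ to a solution $u_\infty$. Both $u_\infty$ and $\Ric-u_\infty$ are nonnegative and have a null vector at time $0$. By Lemma \ref{lem-mp}(ii) both vanish, which contradicts $\Ric>0$. The claim is proved.

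Each application of Claim \ref{claim-contract} doubles $s$. Hence, for every $j$,
$${\rm osc}(t)\le C\theta^j(1+j+\log s(t)),$$
and ${\rm osc}\equiv0$. So $u=a(t)\Ric$, and (\ref{lich}) shows that $a$ is constant.
\end{proof}

We apply this to $h=\nabla^2w$, where $w$ is given by Proposition \ref{prop-w}.

\begin{prop}\label{prop-fast}
There is a constant $a$ such that, for every $m>0$,
$$|h-a\,\Ric|\le C_m(1+\rho)^{-m}\qquad\text{on }M\times\R.$$
\end{prop}

\begin{proof}
Fix a large $r_0$. For $(x,t)$ with $\rho=\rho(x,t)\ge r_0$, set
$$P(x,t)=\{(y,t'):d_t(x,y)\le\sqrt\rho,\ t-\rho\le t'\le t\}.$$
On $P(x,t)$ the distance from $o$ is comparable to $\rho$. By Propositions \ref{prop-decay} and \ref{prop-neck}, $|\Ric|$ is comparable to $\rho^{-1}$ there. Define
$$D(x,t)=\min_{a\in\R}\ \sup_{P(x,t)}\rho(x,t)\,|h-a\,\Ric|,$$
and let $a(x,t)$ be a minimizer. By (\ref{w-bound}), $D\le C$. If $(y,t')\in P(x,t)$ and $\rho(y,t')\ge r_0$, then evaluating at $(y,t')$ gives
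\begin{equation}\label{chain}
|a(x,t)-a(y,t')|\le C\big(D(x,t)+D(y,t')\big).
\end{equation}

We first prove that $\rho^mD$ is bounded. Suppose not. Then the finite numbers $K_i=\sup\,\min(\rho,i)^mD$ tend to infinity. Choose $(x_i,t_i)$ at which $\min(\rho,i)^mD\ge K_i/2$, and let $\rho_i,D_i,a_i$ be the values of $\rho,D,a$ there. Since $D\le C$, we have $\rho_i\to\infty$. The choice of $(x_i,t_i)$ gives
\begin{equation}\label{doubling}
D\le2^{m+1}D_i\qquad\text{wherever }\rho\ge\rho_i/2.
\end{equation}
Rescale as in Proposition \ref{prop-neck}, with $z=0$ at the base point, and put
$$u_i=D_i^{-1}(h-a_i\Ric).$$
This is a solution of (\ref{lich}).

Fix a point of the limit with coordinate $z$ at time $t\le0$. We join $(x_i,t_i)$ to the corresponding point of $M\times\R$ by steps to which (\ref{chain}) applies. First keep $x_i$ fixed and go back in time. By (\ref{speed}), each full step multiplies $\rho$ by at least $1+c_0$, so $C(1+\log s)$ steps suffice. Then move along a minimizing geodesic in the time slice. By (\ref{type-I}), this takes at most $C(1+|z|/\sqrt s)$ steps. For large $i$, all these points satisfy $\rho\ge\rho_i/2$.

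By (\ref{chain}) and (\ref{doubling}), $u_i$ satisfies (\ref{growth}) with respect to $g_i$ on each compact set for large $i$, with a constant independent of the set. So $u_i$ subconverges smoothly to a solution on $\R\times N\times(-\infty,0]$ satisfying (\ref{growth}). By Proposition \ref{prop-liouville}, the limit is $a'\Ric$ for some constant $a'$. On the other hand, the definition of $D_i$ gives
$$\sup_{P(x_i,t_i)}|u_i-a'\Ric|_{g_i}\ge1.$$
This is a contradiction. Hence $D\le C_m\rho^{-m}$.

Now fix $x\neq o$ with $\rho(x,t)\ge r_0$, and sum (\ref{chain}) backward in time. Since $\rho$ grows geometrically along the steps, $a(x,t')$ has a limit $a(x)$ as $t'\to-\infty$, and
$$|a(x,t)-a(x)|\le C_m\rho(x,t)^{-m}.$$
For two such points $x,y$, (\ref{speed}) and (\ref{far-distortion}) give $d_{t'}(x,y)\le C\sqrt{|t'|}$ when $t'$ is sufficiently negative. So $x$ and $y$ are joined at time $t'$ by a bounded number of steps, on which $\rho\ge c|t'|$. Letting $t'\to-\infty$ gives $a(x)=a(y)=:a$. The estimate follows on $\{\rho\ge r_0\}$. On $\{\rho\le r_0\}$ it holds because $h$ and $\Ric$ are bounded.
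\end{proof}

\section{Existence of steady soliton limits}

It remains to show that a rapidly decaying solution of (\ref{lich}) vanishes. Here we use the second inequality in (\ref{algebra}).

\begin{prop}\label{prop-L1}
If $u$ solves (\ref{lich}) on $M\times\R$ and $|u|\le C(1+\rho)^{-n-1}$, then $u\equiv0$.
\end{prop}

\begin{proof}
Let $\|u\|$ be the operator norm, and put
$$I(t)=\int_M\|u\|\,dV_t.$$
By the Bishop--Gromov theorem, $I$ is bounded, and the integral over $\{\rho\ge r\}$ tends to zero as $r\to\infty$, uniformly in $t$.

Fix $t_0$, and let $\psi$ be the bounded solution of
$$\partial_t\psi=\Delta\psi+R\psi,\qquad\psi(\cdot,t_0)=\|u\|(\cdot,t_0).$$
Then $\psi\ge0$. Since $\partial_tdV=-R\,dV$ and the curvature is bounded, $\int_M\psi\,dV_t$ is constant. Moreover, by (\ref{algebra}),
\begin{equation}\label{super}
(\partial_t-\Delta_L)(\psi g\pm u)=\psi\,(Rg-2\Ric)\ge0.
\end{equation}
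Lemma \ref{lem-mp}(i) gives $\|u\|\le\psi$ for $t\ge t_0$. So $I$ is nonincreasing.

Suppose that $u\not\equiv0$. Then $I_0=\lim_{t\to-\infty}I(t)$ is positive and finite. Translating in time by $t_i\to-\infty$, we obtain $Y\in\mathcal K$ and a limit solution $u_\infty$ on $Y$. The uniform decay shows that $\int_Y\|u_\infty\|\,dV_t=I_0$ for all $t$.

Construct $\psi$ on $Y$ as above, starting at $t_0=0$. Then $\|u_\infty\|\le\psi$, and the two integrals agree. Hence $\|u_\infty\|=\psi>0$ for $t>0$. So one of the nonnegative tensors $\psi g\pm u_\infty$ has a null vector at time $1$. By (\ref{super}) and Lemmas \ref{lem-irreducible} and \ref{lem-mp}(ii), this tensor vanishes on $Y\times(0,1]$. Then (\ref{super}) gives $Rg=2\Ric$, and so $(n-2)R=0$. This is impossible, since $n\ge3$ and $R>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-eternal}]
By Propositions \ref{prop-fast} and \ref{prop-L1}, $\nabla^2w=a\,\Ric$ on $M\times\R$. By (\ref{w-bound}), $a>0$. So $f=w/a$ satisfies $\Ric=\nabla^2f$, and $g(t)$ is a steady gradient soliton. The other assertions are contained in Lemma \ref{lem-irreducible} and Propositions \ref{prop-decay}, \ref{prop-w} and \ref{prop-neck}.
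\end{proof}

The following reduction step is the only place where (\ref{monotone}) is used.

\begin{lem}\label{lem-reduce}
Let $(M^n,g(t))$ be a $\kappa$-noncollapsed ancient solution with nonnegative sectional curvature which satisfies (\ref{monotone}). If it has a model splitting off $\R^{j_0}$, $j_0\ge0$, then it has a model $\R^j\times S$ with $j\ge j_0$ and $S$ as in Theorem \ref{theorem-ancient}.
\end{lem}

\begin{proof}
Among all models, choose one of the form $\R^j\times X$ with $j$ maximal. Condition (\ref{monotone}) passes to limits and covers, and hence to $X$. Pick $p\in X$ with $R(p,0)>0$. Then
$$R(p,t)\ge\Lambda^{-1}R(p,0),\qquad\forall~t\ge0.$$
Let $(S,o)$ be the universal cover of a limit of $(X,g_X(t_i+t),p)$ with $t_i\to+\infty$. It is eternal and noncollapsed, has bounded nonnegative sectional curvature, and satisfies $\inf_tR(o,t)>0$.

The product $\R^j\times S$ is a model of the original flow, and so is the product of $\R^j$ with any model of $S$. By the maximality of $j$, no model of $S$ splits off a line. Thus Theorem \ref{theorem-eternal} applies to $S$.
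\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-ancient}]
We use Hamilton's choice of points \cite[Section 16]{H4}. Let $T_i\to\infty$, and choose $(x_i,t_i)$ at which $|t|(t+T_i)R(x,t)$ is at least $1-i^{-1}$ times its supremum over $M\times[-T_i,0]$. Put $Q_i=R(x_i,t_i)$. Since the flow is of Type II, both $Q_i|t_i|$ and $Q_i(t_i+T_i)$ tend to infinity. The flows rescaled by $Q_i$ subconverge to an eternal solution with $R\le1$ and with $R=1$ at the base point. So a model exists, and the theorem follows from Lemma \ref{lem-reduce} with $j_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-soliton}]
Write $\Ric=\nabla^2f$, and let $\phi_t$ be the flow of $-\nabla f$. Since $R+|\nabla f|^2$ is constant, $g(t)=\phi_t^*g$ is an eternal solution with bounded curvature. Moreover,
$$\frac d{dt}R(\phi_t(x))=2\Ric(\nabla f,\nabla f)\ge0,$$
so (\ref{monotone}) holds with $\Lambda=1$. If some model splits off a line, Lemma \ref{lem-reduce} with $j_0=1$ gives the second alternative.

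Assume that no model splits off a line, and fix $x$ with $R(x)>0$. Suppose that $\phi_{t_i}(x)$ tends to infinity for some $t_i\to+\infty$. The scalar curvature at these points is at least $R(x)$. By Lemma \ref{lem-toponogov}(iii) and (iv), the limit based at them gives a model containing a line, a contradiction. So the forward orbit of $x$ is bounded. Along it, $f$ decreases at the rate $|\nabla f|^2$, so the orbit accumulates at a critical point $o$ of $f$. Then $R(o,t)=R(o)\ge R(x)>0$ for all $t$. Theorem \ref{theorem-eternal} now gives the first alternative.
\end{proof}

\end{document}
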